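\documentclass[12pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.8cm,right=2.8cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{atheo}{Theorem}
\renewcommand{\theatheo}{\Alph{atheo}}
\newtheorem{corl}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}
\title{Annihilation of a collapsing interface in certain nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Interfaces in wave equations with a double-well potential follow timelike minimal surfaces while these remain smooth. We determine the singular limit beyond a singularity, and for all later times, for a collapsing sphere in $\R^{1+3}$. The interface does not bounce: it disappears, and all of its energy leaves along the light cone. The potential may be any even nondegenerate double well on as large an interval as one likes, but its growth at infinity is prescribed.
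\end{abstract}

\section{Introduction}

We are interested in what becomes of an interface in a solution of
\begin{equation}\label{nlw}
u_{tt}-\Delta u+\frac1{\eps^2}W'(u)=0,\qquad 0<\eps\ll1,
\end{equation}
after the surface that carries it has become singular. Here $W$ is a double-well potential,
\begin{equation}\label{W1}
W\in C^\infty(\R)\text{ is even},\quad W(u)>0\text{ for }|u|\ne1,\quad W(1)=0,\quad W''(1)=m^2,\ m>0,
\end{equation}
such as $\frac12(1-u^2)^2$. We write $q$ for the solution of $q'=\sqrt{2W(q)}$, $q(0)=0$, and
\[
c_0:=\int_\R q'^2,\qquad e_\eps(u):=\frac\eps2\big(u_t^2+|\nabla u|^2\big)+\frac1\eps W(u).
\]
The function $\sign_{\mathcal O}$ equals $1$ on the set $\mathcal O$ and $-1$ elsewhere. Before singularities appear, the situation is well understood.

\begin{atheo}[\cite{jer,galjer,dpjm}]\label{thmA}
Let $\Gamma\subset[0,T']\times\R^n$ be a smooth compact embedded timelike hypersurface of zero Minkowskian mean curvature, initially at rest, which encloses a region $\mathcal O$. Then \eqref{nlw} has solutions $u_\eps$ such that $u_\eps-\sign_{\mathcal O}\to0$ in $L^2((0,T')\times\R^n)$.
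\end{atheo}

El Smaily and Jerrard \cite{esj} proved, for $n=2$ and the quartic potential, that the solutions of \cite{jer,galjer} have the profile $q$ across $\Gamma$. Del Pino, Jerrard and Musso \cite{dpjm} constructed solutions with expansions to any order, for every $n$ and every $W$ as in \eqref{W1}.

These results stop short of the first singularity of $\Gamma$. The restriction is serious: a sphere at rest collapses to a point, and for $n=2$ every closed curve becomes singular \cite{nt}. Weak solutions of the geometric problem continue past singularities and conserve energy \cite{bhno,bno2}. For the sphere, the natural continuation bounces back to its initial radius and repeats periodically. The question is whether \eqref{nlw} follows such a continuation and, if not, what it does instead.

We answer this question for the sphere in three space dimensions, under the assumption
\begin{equation}\label{W2}
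W(u)=\frac{|u|^3}{\log|u|}\qquad\text{for all sufficiently large }|u|.
\end{equation}
The interface follows the sphere until it collapses. From then on $u_\eps\to-1$, and the whole energy is concentrated on the light cone of the collapse point. In particular, Theorem \ref{thmA} cannot be extended by the bounce, even for data prepared to high order. To our knowledge, this is the first determination of the limit of \eqref{nlw} past the collapse of an interface.

Condition \eqref{W2} places no restriction on any bounded range of $u$. For instance, $W$ may equal $\frac12(1-u^2)^2$ on an arbitrarily large interval. The unmodified quartic potential, however, is not covered by our proof, and neither are nonradial solutions.

The link between \eqref{nlw} and minimal surfaces was derived formally in \cite{neu}. The conditional convergence theorem of \cite{bno1} is not limited to short times, but its hypotheses exclude energy on null hypersurfaces. The varifolds of \cite{bno2} allow such energy, and our theorem shows that this allowance is necessary. Emission of radiation by collapsing walls is familiar from numerical simulations, see \cite{widrow,hs,bp}. Focusing spherical pulses have been studied in nonlinear geometric optics, where a dissipative nonlinearity can absorb the pulse \cite{cr}. In our problem the energy is conserved, and the loss of the interface comes from a transfer of energy to high frequencies.

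\subsection{The collapsing sphere and null coordinates}\label{S.coord}

From now on $n=3$ and $r=|x|$. The minimal hypersurface that starts from the unit sphere at rest is $\{r=R(t)\}$, where $R''=-2R^3$, $R(0)=1$, $R'(0)=0$. Thus $R'^2=1-R^4$, and $R$ first vanishes at
\[
T:=\int_0^1(1-r^4)^{-1/2}dr.
\]
The bouncing continuation is $r=|R(t)|$, $t\ge0$. We set
\[
\mathcal O:=\{(t,x):0\le t<T,\ |x|<R(t)\}.
\]

Assume \eqref{W1} and \eqref{W2}. Smooth radial data that equal $(-1,0)$ outside a ball give a global smooth solution \cite{jorgens}. We extend it evenly to $r<0$, and write
\[
E:=\int_0^\infty e_\eps(u)\,r^2dr
\]
for its conserved energy divided by $4\pi$. For our solutions $E\to c_0$. We use the null coordinates $(s,y)$ given by
\begin{equation}\label{null}
t-T-r=2\eps^{1/3}s,\qquad t-T+r=2\eps^{5/3}y,
\end{equation}
and put $\lambda:=\eps^{4/3}$ and $\rho:=\eps^{-1/3}r=\lambda y-s$. A line $y=\mathrm{const}$ is a light ray that comes in, crosses the axis $\rho=0$, and goes out on the side $\rho<0$. Equation \eqref{nlw} becomes
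\begin{equation}\label{psi}
\psi_{sy}+\rho W'(u)=0,\qquad \psi:=\rho u.
\end{equation}
It implies
\begin{gather}
e_s+f_y=0,\qquad e:=\rho^2\big(\tfrac12u_y^2+\lambda W\big),\quad f:=\rho^2\big(W+\tfrac\lambda2u_s^2\big),\label{cons}\\
(\rho^2W)_s+(\tfrac12\rho^2u_s^2)_y=\rho u_su_y-2\rho W.\label{mom}
\end{gather}
The first identity is conservation of energy. The energy flux through a null segment is $\int e\,dy$ or $\int f\,ds$. We shall often use the resulting \emph{flux bound}: the flux through a graph $t=t(r)\ge0$ with $|t'|\le1$, lying on one side of the axis, is at most $E$. Also, the radial inequality $|r|(u+1)^2\le\int_0^\infty u_r^2r^2dr$ gives
\begin{equation}\label{strauss}
|u|\lesssim1+(\lambda|\rho|)^{-1/2}.
\end{equation}
Throughout, $\eps$ is small, and the constants implicit in $\lesssim$ and $\asymp$ do not depend on it. We fix a smooth even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

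\subsection{Main theorem}

\begin{thm}\label{main}
Assume \eqref{W1} and \eqref{W2}. For small $\eps$ there are smooth radial solutions $u_\eps$ of \eqref{nlw} on $[0,\infty)\times\R^3$, with total energy $4\pi c_0+o(1)$, whose data equal $(-1,0)$ for $|x|\ge2$ and satisfy
\begin{equation}\label{data}
\Big|u_\eps(0,x)-q\Big(\frac{1-|x|}\eps\Big)\Big|+|\partial_tu_\eps(0,x)|\lesssim\eps^2\exp\Big(-\frac{m\,|1-|x||}{2\eps}\Big),
\end{equation}
with the following properties. Whenever $T<t_1<t_2<\infty$,
\begin{gather}
\sup_{0\le t\le t_2}\|u_\eps(t,\cdot)-\sign_{\mathcal O}(t,\cdot)\|_{L^1(\R^3)}\to0,\label{concl1}\\
\sup_{t_1\le t\le t_2}\int_{\{||x|-(t-T)|>\eps^{6/5}\}}e_\eps(u_\eps)(t,x)\,dx\to0\label{concl2}
\end{gather}
as $\eps\to0$.
\end{thm}

Thus for $t>T$ the phase $+1$ is absent, and $e_\eps(u_\eps)\,dx$ converges to the uniform measure of mass $4\pi c_0$ on the sphere $|x|=t-T$. Read backwards in time, the theorem exhibits a shell of radiation that turns entirely into an interface.

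If one is content with a subsequence, the conclusion holds for a generic behavior of $W$ at infinity.

\begin{corl}\label{cor}
Fix $W_0$ satisfying \eqref{W1}. Let $\mathcal W$ be the set of potentials that satisfy \eqref{W1} and equal $W_0$ on $[-2,2]$, with the $C^\infty_{loc}$ topology. There is one family of data as in \eqref{data} with the following property. For every $W$ in a residual subset of $\mathcal W$ there is a sequence $\eps_j\to0$ such that $u_{\eps_j}$ exists on $[0,j]$, and \eqref{concl1}, \eqref{concl2} hold along this sequence.
\end{corl}

The mechanism is the following. The interface survives down to the radius $\eps^{1/3}$, where Lorentz contraction has reduced its width to $\eps^{5/3}$. These are the scales in \eqref{null}. It then becomes a thin pulse whose amplitude grows as it focuses. In a suitable time variable $\sigma$, the profile of the pulse nearly solves
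\begin{equation}\label{model}
\theta_{\sigma y}+3|\theta|\theta=0.
\end{equation}
Because $\int^\infty W(u)u^{-4}du=\infty$, this lasts for a long time, of order $\log\log(1/\eps)$, during which the energy moves to high frequencies. Because $W(u)/|u|^3\to0$, the crossing of the axis itself is almost linear. The pulse that comes out oscillates too fast to form an interface again.

\subsection{Prior results}

We borrow two ideas, and prove the versions we need. The first is the expansion of \cite{dpjm}, which alternately corrects the profile and the position of the interface. In Section \ref{S.approach} we carry it out with estimates that are uniform as the sphere shrinks. The second concerns \eqref{model}, which is the defocusing wave equation in one dimension. Decay on average for this equation was proved by Lindblad and Tao \cite{lt}, and polynomial decay by Wei and Yang \cite{wy}. The weights \eqref{weights} below are a variant of the multipliers of \cite{wy}.

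\section{The approach to the singular point}\label{S.approach}

Here we follow the interface down to radius about $X\eps^{1/3}$, where $X$ may tend to infinity arbitrarily slowly. We also show that almost no energy runs ahead of it.

\begin{proposition}\label{P1}
For every $K\ge1$ there are smooth radial solutions $u=u_\eps$, with data and energy as in Theorem \ref{main}, such that $u(t,\cdot)\to\sign_{\mathcal O}(t,\cdot)$ in measure for each $t<T$, and such that the following holds. If $X=X(\eps)\to\infty$ and $X\le\log(1/\eps)$, then there is $Y\asymp X^5$ such that, for small $\eps$:
\begin{itemize}
\item[(a)] On $\{y=-Y,\ -X\le s\le-X^{-K}\}$ we have $|u-1|\le X^{-K}$ and $\int\rho^2u_s^2\,ds\le X^{-K}$.
\item[(b)] On $\{y=-Y,\ s\ge-X,\ \rho\ge0\}$ we have $\int f\,ds\le X^{-K}$.
\item[(c)] On $\{s=-X,\ -Y\le y\le-1\}$ we have $|u|\le2$ and $\int e\,dy\ge E-X^{-K}$. At its endpoint $y=-1$ we have $|u+1|\le X^{-K}$.
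\end{itemize}
The data depend only on $K$ and on the restriction of $W$ to $[-2,2]$.
\end{proposition}

We work in normal coordinates, in units of $\eps$. Parametrize the sphere by its remaining proper time $\eps\tau=\int_0^Rr^2(1-r^4)^{-1/2}dr$. Thus $\tau$ decreases from $\tau_0\asymp1/\eps$ to $0$. Let $V:=\sqrt{1-R^4}$ and $k:=\eps R^{-3}$. Then
\begin{equation}\label{ktau}
\tfrac13\le k\tau\le1,\qquad k\tau=\tfrac13+O\big((\tau/\tau_0)^{4/3}\big),\qquad kV\tau=\tfrac13+O\big((\tau/\tau_0)^{4/3}\big).
\end{equation}
The point at inward Minkowskian distance $\eps z$ from the sphere is $(t,r)=(t(\tau)+VRkz,\ R-Rkz)$. Its null coordinates are given by
\[
-2\eps^{1/3}s=T-t(\tau)+R-(1+V)Rkz,\qquad -2\eps^{5/3}y=T-t(\tau)-R+(1-V)Rkz.
\]
Since $R^5/10\le T-t(\tau)-R\lesssim R^5$, on $|z|\le\tau/20$ we have $s,y<0$ and
\begin{equation}\label{sizes}
|s|\asymp\tau^{1/3},\quad|y|\asymp\tau^{5/3},\qquad -s_\tau\asymp s_z\asymp|s|/\tau,\quad -y_\tau\asymp-y_z\asymp|y|/\tau.
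\end{equation}
These signs show that $(\tau,z)$ are coordinates there. We have $\eps^{-2}(-dt^2+dr^2)=-\alpha^2d\tau^2+dz^2$, where $\alpha:=1+2kz$, and \eqref{nlw} reads
\[
\mathcal F(u):=\frac1{\alpha r^2}\partial_\tau\Big(\frac{r^2}\alpha u_\tau\Big)-u_{zz}+\frac{6k^2z}{(1-kz)(1+2kz)}u_z+W'(u)=0.
\]

Say that $h(\tau)$ has \emph{order} $j$ if $|\partial_\tau^ih|\lesssim\tau^{-j-i}$ for all $i$. Say that $F(\tau,\zeta)$ has order $j$ if $|\partial_\tau^i\partial_\zeta^lF|\lesssim\tau^{-j-i}\exp(-\mu|\zeta|)$ for all $i,l$ and all $\mu<m$. Here $\tau$ ranges from a large constant up to $\tau_0$. The functions $k$ and $kV$ have order $1$. Multiplication by $\zeta$ preserves the order of $F$.

\begin{lem}\label{L.approx}
For every $N\ge4$ there are $h(\tau)$ of order $1$, with $h(\tau_0)=h'(\tau_0)=0$, and $\phi(\tau,\zeta)$ of order $2$, such that with $\zeta:=z-h(\tau)$ the function $\mathcal F(q(\zeta)+\phi(\tau,\zeta))$ has order $N$ on $|\zeta|\le\tau/50$. Up to terms of higher order, $h$ and $\phi$ do not depend on $N$.
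\end{lem}

\begin{proof}
We need to invert two operators. Let $\mathcal L:=-\partial_\zeta^2+W''(q)$. If $F$ has order $j$ and $\int Fq'\,d\zeta=0$, then
\[
\mathcal L^{-1}F:=-q'(\zeta)\int_0^\zeta q'(\zeta')^{-2}\Big(\int_{-\infty}^{\zeta'}Fq'\Big)d\zeta'
\]
has order $j$. Next let $\mathcal Jh:=h''+2kVh'-6k^2h$. By \eqref{ktau}, in the variable $\log\tau$ the operator $\tau^2\mathcal J$ is a uniformly integrable perturbation of a constant coefficient operator with exponents $1$ and $-2/3$. So if $F(\tau)$ has order $j\ge3$, Gronwall's inequality shows that the solution of $\mathcal Jh=F$ with zero data at $\tau_0$ satisfies
\[
|h|+\tau|h'|\lesssim\int_\tau^{\tau_0}(\tau'/\tau)^{2/3}\tau'^{\,1-j}\,d\tau'\lesssim\tau^{2-j}.
\]
By the equation, $h$ has order $j-2$.

For $h=\phi=0$ the error is $6k^2\zeta q'$ plus a term of order $3$. Since $\int\zeta q'^2=0$, the choice $\phi=-6k^2\mathcal L^{-1}(\zeta q')$ leaves an error of order $3$.

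Suppose the error $F$ has order $j\ge3$. Multiplying it by $\chi(100\zeta/\tau)$ changes it by a term of arbitrarily high order, so we may regard it as defined for all $\zeta$. In the variables $(\tau,\zeta)$, the function $h$ enters $\mathcal F$ only through $z=\zeta+h$ and through the substitution of $\partial_\tau-h'\partial_\zeta$ for $\partial_\tau$. Adding $\tilde h$ of order $j-2$ to $h$, and $\tilde\phi$ of order $j$ to $\phi$, therefore changes the error by $-q'\mathcal J\tilde h+\mathcal L\tilde\phi$, up to terms of order $j+1$. Solve $c_0\mathcal J\tilde h=\int Fq'\,d\zeta$, and let $\tilde\phi:=\mathcal L^{-1}(q'\mathcal J\tilde h-F)$. The new error has order $j+1$.
\end{proof}

Let $d:=10^{-3}$. In the \emph{strip} $|\zeta|\le8d\tau$, define
\[
U:=\sign\zeta+\chi\Big(\frac\zeta{d\tau}\Big)(q+\phi-\sign\zeta),\qquad
\mathcal V:=m^2+\chi\Big(\frac\zeta{d\tau}\Big)\big(W''(q)-m^2\big).
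\]
Extend $U$ by $\pm1$ and $\mathcal V$ by $m^2$ on the two sides of the strip. Let $u$ be the solution of \eqref{nlw} with the same data as $U$ at $t=0$. There $\tau=\tau_0$ and $\zeta=(1-r)/\eps$, so \eqref{data} holds and $E\to c_0$. Since $W'''$ is bounded, $\omega:=\rho(u-U)$ satisfies, for $\rho>0$,
\begin{equation}\label{omega}
\omega_{sy}+\mathcal V\omega=G,\qquad
|G|\lesssim\frac{\omega^2}\rho+\mathbf 1_{|\zeta|\le2d\tau}\big(\tau^{-2}|\omega|+\rho|\mathcal F(U)|\big),
\end{equation}
and $\mathcal F(U)$ has order $N$.

Let $s_*:=X^{-K}$. We estimate $\omega$ on broken lines $\Sigma_\tau$ made of three pieces:
\begin{itemize}
\item The \emph{normal segment} is $\{\tau=\mathrm{const},\ |\zeta|\le8d\tau\}$.
\item The \emph{outer segment} runs from its outer end toward the future, with $s$ constant, up to $y=-1$.
\item The \emph{inner segment} runs from its inner end toward the future, with $y$ constant. If $\lambda y\le-s_*/2$ it ends on the axis. Otherwise it ends at $s=-s_*$, and then $\rho\ge s_*/2$ on it.
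\end{itemize}
Let $\tau_1\asymp X^3$ be the value for which the outer segment lies on $s=-X$. The edges of the strip are timelike, so the curves $\Sigma_\tau$, $\tau_1\le\tau\le\tau_0$, are disjoint. On $\Sigma_\tau$ we have $s_*/2\le|s|\lesssim\tau^{1/3}$ and $1\le|y|\lesssim\tau^{5/3}$.

The region that these curves sweep out is bounded by $\Sigma_{\tau_0}$, $\Sigma_{\tau_1}$, the axis, and null segments on $y=-1$, $s=-s_*$ and $\lambda y=-s_*/2$. We call these three the \emph{lateral segments}. They lie to the future of the region. By finite speed of propagation, $\omega=0$ on and below $\Sigma_{\tau_0}$.

\begin{lem}\label{L.stab}
If $N$ is large enough, then $|\omega|\lesssim\tau^{1-N/2}$ on $\Sigma_\tau$ for $\tau_1\le\tau\le\tau_0$. Moreover, on every inner, outer or lateral segment, the appropriate one of
\begin{equation}\label{nullflux}
\int\big(|s|\omega_s^2+|y|\omega^2\big)ds,\qquad\int\big(|y|\omega_y^2+|s|\omega^2\big)dy
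\end{equation}
is $O(\tau_1^{-N})$.
\end{lem}

\begin{proof}
We multiply \eqref{omega} by $\Xi\omega$, where
\begin{gather*}
\Xi:=-\chi\Big(\frac\zeta{4d\tau}\Big)\tau\partial_\tau+\Big(1-\chi\Big(\frac\zeta{4d\tau}\Big)\Big)\Xi_0,\\
\Xi_0:=\Big(3-\frac1{1+|s|}-\frac1{1+|y|}\Big)\big(|s|\partial_s+|y|\partial_y\big).
\end{gather*}
Here $\partial_\tau$ is taken at fixed $\zeta$, and $\Xi=\Xi_0$ outside the strip. The flux of the associated energy current through $\Sigma_\tau$, plus its flux through the parts of the lateral segments already passed, equals the integral of a bulk term over the past of $\Sigma_\tau$. The axis contributes nothing, since $\omega$ vanishes there and $\Xi_0$ is tangent to it. The fluxes through null segments are comparable to \eqref{nullflux}.

\emph{The strip.} Put $\tilde\chi:=\chi(\zeta/2d\tau)$, $D:=\partial_\zeta-q''/q'$, and
\[
\mathcal N(\tau):=\tau\int_{|\zeta|\le8d\tau}\Big(\omega_\tau^2+(D\omega)^2+\tau^{-2}\omega^2+(1-\tilde\chi)(\omega_\zeta^2+\omega^2)\Big)d\zeta.
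\]
Note that $|\omega_\zeta|\lesssim|D\omega|+|\omega|$. For $|\zeta|\le4d\tau$, the density of the flux through the normal segment is
\[
\tfrac\tau2\big(\alpha^{-1}\omega_\tau^2+\alpha(\omega_\zeta^2+\mathcal V\omega^2)-\alpha^{-1}h'^2\omega_\zeta^2\big).
\]
Apart from the contribution of $G$, the density of the bulk term with respect to $d\tau\,d\zeta$ is
\[
-\tfrac12\partial_\tau(\tau\alpha)(\omega_\zeta^2+\mathcal V\omega^2)+O\big(\omega_\tau^2+\tau^{-4}(\omega_\zeta^2+\omega^2)\big).
\]
For $4d\tau\le|\zeta|\le8d\tau$ we have $\mathcal V=m^2$. By \eqref{sizes}, in the coordinates $(\tau,\zeta)$ the field $\Xi/\tau$ is bounded and uniformly future timelike there, and the covariant derivative of $\Xi$ is bounded. So in this zone the flux density is comparable to $\tau(\omega_\tau^2+\omega_\zeta^2+\omega^2)$, and the bulk density is $O(\omega_\tau^2+\omega_\zeta^2+\omega^2)$.

For $F$ of compact support, integration by parts gives
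\[
\int F\big(\omega_\zeta^2+W''(q)\omega^2\big)d\zeta=\int\Big(F(D\omega)^2+F_\zeta\,\omega D\omega+\tfrac12F_{\zeta\zeta}\,\omega^2\Big)d\zeta.
\]
We use this with $F=\tilde\chi\alpha$ and with $F=\tilde\chi\partial_\tau(\tau\alpha)$. In both cases $|\partial_\zeta^lF|\lesssim\tau^{-l}$. Also, $\mathcal V-W''(q)$ is exponentially small in $\tau$. It follows that the bulk term, integrated over the normal segment, is $O(\mathcal N/\tau)$. It also follows that, for a large constant $C_1$,
\[
\mathcal E(\tau):=(\text{flux through }\Sigma_\tau)+\frac{C_1}\tau\int\tilde\chi\,\omega^2d\zeta
\]
is comparable to $\mathcal N(\tau)$ plus the integrals \eqref{nullflux} over the inner and outer segments. The derivative of the added term is $O(\mathcal N/\tau)$.

\emph{Outside the strip.} Here direct computation shows that the bulk density with respect to $ds\,dy$ is at most a constant multiple of
\begin{equation}\label{bulk}
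-\frac{|y|\,\omega_y^2}{2(1+|s|)^2}-\frac{|s|\,\omega_s^2}{2(1+|y|)^2}-m^2\omega^2+G\,\Xi_0\omega.
\end{equation}

\emph{The term $G$.} We have $\mathcal E(\tau_0)=0$. Assume that $\mathcal E(\tau)\le\tau^{-N}$ on an interval ending at $\tau_0$. The Sobolev inequality on the normal segment, followed by integration along the null segments, gives $|\omega|\lesssim\tau^{1-N/2}$ on $\Sigma_\tau$. Here we used $s_*\gtrsim\tau^{-K}$. By \eqref{omega}, the integral of $|G\,\Xi\omega|$ over the normal segment is then $O(\mathcal N/\tau+\tau^{3-2N})$.

On an outer segment $\rho\ge1$. On an inner segment
\begin{equation}\label{hardy}
\|\omega/\rho\|_{L^2(ds)}\lesssim s_*^{-1}\big(\|\omega_s\|_{L^2(ds)}+\|\omega\|_{L^2(ds)}\big),
\end{equation}
by Hardy's inequality if it reaches the axis, and trivially otherwise. On these segments $|G|\lesssim\tau^{1-N/2}|\omega/\rho|$. All the weights in \eqref{bulk} and \eqref{hardy} are bounded above and below by powers of $\tau$ that depend only on $K$. So for $N$ large, the integral of \eqref{bulk} over each such segment is nonpositive.

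Altogether,
\[
\mathcal E(\tau)+(\text{lateral flux})\le C\int_\tau^{\tau_0}\mathcal E(\tau')\frac{d\tau'}{\tau'}+C_N\tau^{4-2N}.
\]
For small $\eps$ the constant $C$ depends only on $W|_{[-2,2]}$, and not on $N$. This follows from the last assertion of Lemma \ref{L.approx}, because $\tau\ge\tau_1\to\infty$. If $2N-4>C$, Gronwall's inequality bounds the left side by $O(\tau^{4-2N})$. This improves the assumption on $\mathcal E$. As $\tau$ decreases, $\mathcal E$ is continuous except for one downward jump. So the bound holds down to $\tau_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
By \eqref{sizes}, for a large constant $C_2$ the inner segment of $\Sigma_{C_2\tau_1}$ contains the range $-X\le s\le-s_*$. Let $-Y$ be the value of $y$ on it. Then $Y\asymp X^5$.

Outside the strip we have $u=\pm1+\omega/\rho$, so
\[
\rho u_s=\omega_s+\omega/\rho,\qquad\rho u_y=\omega_y-\lambda\omega/\rho,\qquad\rho^2W(u)\lesssim\omega^2+|\omega|^3/\rho.
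\]
By Lemma \ref{L.stab} and \eqref{hardy}, the energy flux through each inner or lateral segment is therefore $O(s_*^{-C}\tau_1^{-N})$, with $C$ absolute. The same bound holds for the integral in (a). Take $N$ large. Then (a) and the pointwise bounds in (c) follow from Lemma \ref{L.stab}.

By conservation of energy, the flux through $\{y=-Y,\ s\ge-s_*,\ \rho\ge0\}$ equals the flux through the parts of the lateral segments that lie in $y\le-Y$. This gives (b). The data carry no energy in $y\ge-1$. So $E$ is the sum of the flux through $\{y=-1,\ s\le-X\}$ and the fluxes in (b) and (c). This completes the proof of (c).

Finally, fix $t<T$. A point with $0<r<T-t$ lies below $\Sigma_{\tau_0}$, or on some $\Sigma_\tau$ with $\tau\gtrsim1/\eps$. Hence $u-U\to0$ there. The energy in $r\ge T-t$ is at most the flux through $\{y=-1,\ s\le-X\}$, which tends to $0$. With
\begin{equation}\label{Phi}
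\Phi(u):=\int_{-1}^u\sqrt{2W},\qquad|\nabla_{t,x}\Phi(u)|\le e_\eps(u),
\end{equation}
integration from $r=\infty$ shows that $\Phi(u)\to0$, and so $u\to-1$, in that region.
\end{proof}

\section{Passage through the focus}\label{S.focus}

We fix the parameters
\begin{gather*}
L:=\log(1/\eps),\qquad S:=\log L,\qquad X:=S^{10^{-6}},\qquad Z_0:=S^{3/5},\qquad Z_*:=S^{2000},\\
s_g:=\lambda Z_*^3,\qquad s_1:=\exp(-S^{12}).
\end{gather*}
Every power of $S$ is $o(L)$, and every power of $1/s_1$ is $o(1/\eps)$. We take $u$ from Proposition \ref{P1}, with $K$ so large that $X^{-K}\le Z_*^{-20}$. From now on we use $\xi:=y+Y+1$ in place of $y$, and we set
\[
g(s):=\psi|_{\xi=1},\qquad\theta:=\psi-g.
\]
We shall prove that shortly after the collapse the pulse still holds all the energy, but has become small in $L^2$.

\begin{proposition}\label{P2}
At $s=s_1$,
\[
\frac12\int_1^{Z_0}\theta_\xi^2\,d\xi=E+o(1),\qquad\int_1^{Z_0}\theta^2\,d\xi\lesssim S^{-1/15}.
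\]
\end{proposition}

Suppose that $s_g\le|s|\le\frac14$ and $1\le\xi\le Z_*$. Then $\big||\rho|-|s|\big|\lesssim\lambda Z_*\ll|s|$. We have $\theta_\xi=\rho u_y+\lambda u$, and \eqref{strauss} gives $\|\lambda u\|_{L^2(1,Z_*)}\lesssim Z_*^{-1}$. So by the flux bound,
\begin{equation}\label{apriori}
\frac12\int_1^{Z_*}\theta_\xi^2\,d\xi\le E+CZ_*^{-1},\qquad\theta^2\lesssim\xi.
\end{equation}
On this range of $s$, let $\ell:=\log(1/|s|)$, and define a new time $\sigma$ by
\[
d\sigma=\frac{ds}{|s|\ell},\qquad\sigma=\log\ell\ \text{ for }s<0,\qquad\sigma(s_g)=\sigma(-s_g).
\]
Note that $\sigma(s_g)=S+O(1)$. Finally, let
\[
P(s,\theta):=|s|^3\ell\,W(1+\theta/|s|).
\]

\begin{lem}\label{L.red}
For $s_g\le|s|\le\frac14$ and $1\le\xi\le Z_*$,
\begin{equation}\label{red}
\theta_{\sigma\xi}=-P_\theta+G,\qquad|P_\theta|\lesssim\xi,\qquad|G|\lesssim\xi\,\delta(s),
\end{equation}
where $\delta:=\big|g-|s|\big|(1+|g|)+(1+g^2)\lambda Z_*/|s|$. If $I$ is an interval on which $s_g\le|s|\le s'\le\frac14$, and $\eta:=\int_If|_{\xi=1}\,ds\le1$, then
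\begin{equation}\label{delta}
\int_I\delta\,d\sigma\lesssim s'+S\eta^{1/3}+L^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Let $n(\rho,\psi):=\rho W'(\psi/\rho)$, which is even in $\rho$. Then $\theta_{\sigma\xi}=-|s|\ell\,n(|\rho|,\theta+g)$ and $P_\theta=|s|\ell\,n(|s|,\theta+|s|)$. We have $|W''(v)|\lesssim1+|v|/\log(2+|v|)$. Considering separately the cases $|\psi/\rho|\ge|s|^{-1/2}$ and $|\psi/\rho|<|s|^{-1/2}$, we find that for $|\rho|\asymp|s|$,
\[
|s|\ell\,|n_\psi|\lesssim1+|\psi|,\qquad|s|\ell\,|n_\rho|\lesssim(1+\psi^2)/|s|.
\]
Together with \eqref{apriori} and $P_\theta(s,0)=0$, this gives \eqref{red}.

The integral of $\lambda Z_*/|s|$ with respect to $\sigma$ is $O(1/L)$. Let $A$ be a large constant. Where $|g|\le A|\rho|$, the rest of $\delta$ is $O(|s|)$, and contributes $O(s')$. Where $|g|>A|\rho|$, it is $O(|g|+g^2)$, and by \eqref{W2}
\[
|s|\ell f\gtrsim\frac{\ell\,|g|^3}{\log|g/\rho|}\gtrsim\min(|g|^3,g^2).
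\]
By H\"older's inequality, this set contributes $O(\eta+S^{2/3}\eta^{1/3})$.
\end{proof}

The next lemma limits how far the energy can lag behind the front before the focus is reached.

\begin{lem}\label{L.tail}
Let $X^{100}\le Z\le Z_*$ and $s_0:=Z^{-1/100}$. For $-s_0\le s\le-s_g$,
\[
\int_1^ZP\,d\xi\lesssim Z^{49/50},\qquad\frac12\int_1^Z\theta_\xi^2\,d\xi\ge E-C\sigma Z^{-1/50}.
\]
\end{lem}

\begin{proof}
\emph{From $-X$ to $-s_0$.} Here $\rho=(1+o(1))|s|$. Let
\[
A(s):=\int_1^Z\xi^{1/2}e\,d\xi+Z^{1/2}\int_{-X}^sf|_{\xi=Z}\,ds',\qquad B(s):=\int_1^Z\xi^{-1/2}\rho^2W\,d\xi.
\]
By \eqref{cons}, \eqref{mom} and Young's inequality,
\begin{align*}
A'&=f|_{\xi=1}+\tfrac12B+\tfrac\lambda4\int_1^Z\xi^{-1/2}\rho^2u_s^2\,d\xi,\\
B'&\le\tfrac12\rho^2u_s^2|_{\xi=1}-\tfrac18\int_1^Z\xi^{-3/2}\rho^2u_s^2\,d\xi+2\int_1^Z\xi^{1/2}u_y^2\,d\xi.
\end{align*}
Since $\lambda Z\ll|s|$, it follows that
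\[
(A+|s|B)'\le5A/|s|+\big(f+|s|\rho^2u_s^2\big)\big|_{\xi=1}.
\]
By Proposition \ref{P1}(a) and (b), the last term has integral $O(X^{1-K})$.

By (c) and the flux bound, at $s=-X$ the energy in $\xi\ge Y$ is at most $X^{-K}$. Hence $|u+1|\lesssim Z^{1/2}X^{-K/2}$ for $Y\le\xi\le Z$. Since $|u|\le2$ for $\xi\le Y$, initially $A+|s|B\lesssim X^3Y^{1/2}\lesssim X^6$. Gronwall's inequality now gives
\[
A+s_0B\lesssim X^{11}s_0^{-5}\le Z^{1/5}\qquad\text{at }s=-s_0.
\]
At this time $|g-s_0|\lesssim Z_*^{-20}$ by (a), so $1+\theta/s_0=u+O(Z_*^{-19})$. Using also \eqref{cons} and (c), we obtain
\begin{equation}\label{entry}
\int_1^ZP\,d\xi\lesssim Z^{3/4},\qquad\frac12\int_1^Z\frac{Z-\xi}{Z-1}\,\theta_\xi^2\,d\xi\ge E-CZ^{-3/10}\qquad\text{at }s=-s_0.
\end{equation}

\emph{From $-s_0$ to $-s_g$.} We use (a) where $|s|\ge X^{-K}$, and (b) with \eqref{delta} where $|s|\le X^{-K}$. This gives
\begin{equation}\label{deltain}
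\int_{\{-s_0\le s\le-s_g\}}\delta\,d\sigma\lesssim Z_*^{-6}.
\end{equation}
Let $v:=1+\theta/|s|$. The derivative of $P$ at fixed $\theta$ is
\[
P_\sigma=|s|^3\ell^2\big[(v-1)W'(v)-(3-1/\ell)W(v)\big].
\]
For large $|v|$, \eqref{W2} implies $(v-1)W'(v)\le\big(3-(1+\log|v|)^{-1}\big)W(v)$. By \eqref{apriori}, $1+\log|v|\le\ell+C\log Z$. Thus, for all the values of $v$ that occur,
\[
P_\sigma\le C\frac{\log Z}\ell P+C|s|^3\ell^2.
\]
Since $\theta$ vanishes at $\xi=1$, \eqref{red} gives $\theta_\sigma=\int_1^\xi(G-P_\theta)$. Therefore
\[
\frac d{d\sigma}\int_1^ZP\,d\xi=\int_1^ZP_\sigma\,d\xi-\frac12\Big(\int_1^ZP_\theta\,d\xi\Big)^2+O(Z^4\delta).
\]
On our interval $\int\ell^{-1}\log Z\,d\sigma\le100$ and $\int|s|^3\ell^2d\sigma\lesssim Z^{-1/50}$. The first assertion now follows from \eqref{entry}, \eqref{deltain} and Gronwall's inequality. The second follows from the first and \eqref{entry}, because $P(s,0)=0$ and hence
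\[
\frac d{d\sigma}\,\frac12\int_1^Z\frac{Z-\xi}{Z-1}\,\theta_\xi^2\,d\xi=-\frac1{Z-1}\int_1^ZP\,d\xi+O(Z^2\delta).\qedhere
\]
\end{proof}

We can now cross the axis. Almost all the energy is transmitted, and so very little is left to disturb the front of the outgoing pulse.

\begin{lem}\label{L.cross}
For $1\le\xi\le Z_*$ we have $|\theta_\xi(s_g,\xi)-\theta_\xi(-s_g,\xi)|\lesssim Z_*^3/L$. Moreover,
\begin{equation}\label{deltaout}
\int_{\{s_g\le|s|\le s_1\}}\delta\,d\sigma\lesssim S^{-12}.
\end{equation}
\end{lem}

\begin{proof}
For $|s|\le s_g$ and $1\le\xi\le Z_*$ we have $|\rho|\le2s_g$, so $\log(1/(\lambda|\rho|))\gtrsim L$. By \eqref{strauss} and \eqref{W2},
\[
|\rho W'(u)|\lesssim\frac1{\lambda\log(1/(\lambda|\rho|))}\lesssim\frac1{\lambda L}.
\]
Integrating \eqref{psi} in $s$ gives the first assertion.

Combine it with Lemma \ref{L.tail} for $Z=Z_*$. We find that $\int_1^{Z_*}e\,d\xi\ge E-CS^{-39}$ at $s=s_g$. The segment $\{s=s_g,\ 1\le\xi\le Z_*\}$ and the ray $\{\xi=1,\ s\ge s_g\}$ together form a graph of slope $\pm1$ over an interval of $r<0$. By the flux bound,
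\[
\int_{s_g}^\infty f|_{\xi=1}\,ds\lesssim S^{-39}.
\]
So \eqref{deltaout} follows from \eqref{delta} for $s>0$, and from \eqref{deltain} for $s<0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
We work on $s_g\le|s|\le s_1$ and $1\le\xi\le Z_0$. The time $\sigma$ runs from $\sigma_1=12\log S$ to $\sigma_2\asymp S$.

If $|\theta|\ge|s|^{1/2}$, then \eqref{W2} gives $P_\theta=3|\theta|\theta\,\big(1+O((1+|\log|\theta||)/\ell)\big)$. Otherwise both $P_\theta$ and $\theta^2$ are $O(|s|\ell)$. So $|P_\theta-3|\theta|\theta|\lesssim Z_0^2/\ell$. Since $\int\ell^{-1}d\sigma\lesssim S^{-12}$, Lemmas \ref{L.red} and \ref{L.cross} give
\begin{equation}\label{pert}
\theta_{\sigma\xi}=-3|\theta|\theta+\tilde G,\qquad\theta|_{\xi=1}=0,\qquad\int_{\sigma_1}^{\sigma_2}\sup_\xi|\tilde G|\,d\sigma\lesssim S^{-10}.
\end{equation}
At $\sigma(\pm s_g)$ the function $\theta$ has a jump. By Lemma \ref{L.cross}, its $C^1$ norm is smaller than every negative power of $S$, so it does not affect the estimates below.

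Let $\beta:=1/100$, and define
\begin{gather}
a:=\sigma^{-\beta/2}\xi^\beta,\qquad b:=\frac{\beta\sigma a}\xi,\qquad c:=\frac{2\beta a}{3\xi},\label{weights}\\
Q(\sigma):=\int_1^{Z_0}\Big(\frac a2\theta_\xi^2+b|\theta|^3-\frac{c_\xi}2\theta^2\Big)d\xi.\notag
\end{gather}
All three terms of $Q$ are nonnegative. Let $p:=-3\int_1^\xi|\theta|\theta$, so that $\theta_\sigma=p+\int_1^\xi\tilde G$. Integration by parts and \eqref{apriori} yield
\begin{align*}
Q'={}&\int_1^{Z_0}\Big(\frac{a_\sigma}2\theta_\xi^2+c\,\theta_\xi p+\frac{b_\xi}2p^2\Big)d\xi
+\int_1^{Z_0}\Big((a_\xi+b_\sigma-3c)|\theta|^3-\frac{c_{\xi\sigma}}2\theta^2\Big)d\xi\\
&-\Big(a|\theta|^3+\frac b2p^2+c\,\theta p\Big)\Big|_{\xi=Z_0}+O\big(S^3\sup_\xi|\tilde G|\big).
\end{align*}
The first integrand is nonpositive, because $a_\sigma<0$ and
\[
a_\sigma b_\xi=\tfrac12(1-\beta)\beta^2a^2\xi^{-2}\ge\tfrac49\beta^2a^2\xi^{-2}=c^2.
\]
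The second is nonpositive, because $a_\xi+b_\sigma=(2-\beta/2)\beta a/\xi\le3c$ and $c_{\xi\sigma}>0$. At $\xi=Z_0$,
\[
\frac b2p^2+c\,\theta p\ge-\frac{c^2\theta^2}{2b}\ge-\frac{a\,\theta^2}{\sigma Z_0}\ge-\frac a2|\theta|^3-\frac{4a}{(\sigma Z_0)^3}.
\]
Hence
\begin{equation}\label{Qest}
Q(\sigma_2)+\frac12\int_{\sigma_1}^{\sigma_2}a|\theta|^3\big|_{\xi=Z_0}\,d\sigma\le Q(\sigma_1)+o(1).
\end{equation}

We next bound $Q(\sigma_1)$. At $s=-s_1$ we have $|\theta|^3\lesssim P+s_1$. So for $X^{100}\le Z\le Z_0$, Lemma \ref{L.tail} and \eqref{apriori} give
\[
\int_1^Z|\theta|^3d\xi\lesssim Z^{49/50},\qquad\int_Z^{Z_0}\theta_\xi^2\,d\xi\lesssim\sigma_1Z^{-1/50}.
\]
We sum over dyadic $Z$, using $\beta<1/50$ and $\theta^2\le1+|\theta|^3$. The result is
\[
Q(\sigma_1)\lesssim X^{100}\log S=o(S^{\beta/10}).
\]

On the other hand, $a\gtrsim S^{\beta/10}$ on $\xi=Z_0$, and $b\gtrsim S^{1+\beta/10}/Z_0$ at $\sigma=\sigma_2$. Thus \eqref{Qest} implies
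\[
\int_{\sigma_1}^{\sigma_2}|\theta|^3\big|_{\xi=Z_0}\,d\sigma=o(1),\qquad\int_1^{Z_0}|\theta|^3\big|_{\sigma=\sigma_2}\,d\xi\lesssim Z_0/S.
\]
By \eqref{pert}, the first of these integrals is, up to $o(1)$, the decrease of $\frac12\int_1^{Z_0}\theta_\xi^2$ between $\sigma_1$ and $\sigma_2$. At $\sigma_1$ that quantity is $E+o(1)$, by Lemma \ref{L.tail} and \eqref{apriori}. This proves the first claim. By H\"older's inequality, the second bound gives $\int_1^{Z_0}\theta^2\lesssim Z_0S^{-2/3}=S^{-1/15}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

It remains to follow the outgoing pulse for times $t-T$ of order one, that is, up to $s\asymp\eps^{-1/3}$. We do so by testing against a linear Klein--Gordon wave. The only information about $u$ needed for $s>s_1$ is the flux bound and \eqref{strauss}. Let $M(s):=S(1+s)^{5/4}$.

\begin{lem}\label{L.out}
For every $C_3>0$, uniformly for $1\le\bar s\le C_3\eps^{-1/3}$,
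\[
\int_{|\xi|\le2M(\bar s)}e(\bar s,\xi)\,d\xi\ge E-o(1).
\]
\end{lem}

\begin{proof}
We write $\|\cdot\|$ for the $L^2(d\xi)$ norm. On the region $s_1\le s\le\bar s$, $|\xi|\le2M(s)$, we have $\lambda M=o(s)$, and so $-\rho\asymp s$. By the flux bound and \eqref{strauss}, on each section $s=\mathrm{const}$ of this region
\begin{equation}\label{sec}
\|\rho u_y\|\lesssim1,\qquad\|\psi_\xi-\rho u_y\|=\|\lambda u\|=o(1).
\end{equation}

\emph{The test wave.} Extend $\theta(s_1,\cdot)$ from $[1,Z_0]$ to a function $\theta_*\in H^1(\R)$ that is affine on $[Z_0,Z_0+1]$ and vanishes outside $[1,Z_0+1]$. By Proposition \ref{P2}, $\theta(s_1,Z_0)^2\le2\int_1^{Z_0}|\theta\theta_\xi|\lesssim S^{-1/30}$. Hence $\|\theta_*\|\lesssim S^{-1/60}$ and $\|\theta_*'\|^2=2E+o(1)$. Define $w$ through its Fourier transform in $\xi$:
\[
\hat w(s,\nu):=\exp\big(im^2(s-s_1)/\nu\big)\,(1-\chi(\nu))\,\hat\theta_*(\nu).
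\]
Then $w_{s\xi}+m^2w=0$ and $\|w_\xi(s_1)-\theta_*'\|=o(1)$. Plancherel's theorem gives
\begin{equation}\label{w1}
\begin{gathered}
\|w\|+\|w_s\|\lesssim S^{-1/60},\qquad\|w_\xi\|^2=2E+o(1),\\
\|\xi w\|+\|\xi w_s\|+\|\xi w_\xi\|\lesssim Z_0+s.
\end{gathered}
\end{equation}
Consider the part of $w$ at dyadic frequency $\nu\ge1$, for $s\ge\frac14$. It is $O(\nu^{-1/2})$ by Bernstein's inequality. By van der Corput's lemma and $\|\theta_*'\|_{L^1}\lesssim Z_0^{1/2}$, it is also $O(Z_0^{1/2}\nu^{1/2}s^{-1/2})$. Splitting the sum at $\nu=s^{1/2}$, we obtain
\begin{equation}\label{w2}
\sup_\xi|w|\lesssim Z_0^{1/2}s^{-1/4}\qquad\text{for }s\ge\tfrac14.
\end{equation}

\emph{The pairing.} Let $\kappa:=\chi(\xi/M(s))$ and $I(s):=\int\psi_\xi\,(\kappa w)_\xi\,d\xi$. By \eqref{w1}, $\|(\kappa w)_\xi-w_\xi\|=o(1)$ uniformly in $s$. So $I(s_1)=2E+o(1)$. By the Cauchy--Schwarz inequality and \eqref{sec}, it suffices to prove that $I(\bar s)=I(s_1)+o(1)$. From \eqref{psi},
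\begin{align*}
I'={}&\int\big(W''(u)-m^2\big)\rho u_y\,\kappa w\,d\xi+\lambda\int\big(W'(u)-m^2u\big)\kappa w\,d\xi\\
&+\int\psi_\xi\big(\kappa_sw_\xi+\kappa_\xi w_s+\kappa_{s\xi}w\big)d\xi=:I_1+I_2+I_3.
\end{align*}
The derivatives of $\kappa$ are $O((1+s)^{-1})$ and are supported in $|\xi|\ge M$. By \eqref{w1},
\[
\int|I_3|\,ds\lesssim\int_0^\infty\frac{Z_0+s}{(1+s)M(s)}\,ds\lesssim\frac{Z_0}S.
\]
Next, $|W'(u)-m^2u|\lesssim1+W(u)$ and $|w|\lesssim1$. The flux bound on the lines $\xi=\mathrm{const}$ gives
\[
\int|I_2|\,ds\lesssim\lambda M(\bar s)\big(\bar s+s_1^{-2}\big)=o(1).
\]

For $I_1$, let $J$ be an interval of values of $s$. The flux bound and \eqref{w1} imply
\begin{equation}\label{max}
\int_J\!\int\rho^2W\kappa^2w^2\,d\xi\,ds\le E\int\sup_{s\in J}w^2\,d\xi\lesssim(1+|J|)S^{-1/30}.
\end{equation}
On $J=[s_1,\frac14]$ we have $\int_Jd\sigma\lesssim\log S$. Moreover,
\[
s\ell\,|W''(u)-m^2|\lesssim1+(s\ell\rho^2W)^{1/3}\lesssim1+(s\ell\rho^2W)^{1/2},
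\]
as one sees from \eqref{W2} by considering the cases $|u|\ge s^{-1/2}$ and $|u|<s^{-1/2}$. So \eqref{sec}, \eqref{w1} and \eqref{max} give $\int_J|I_1|\,ds\lesssim S^{-1/60}\log S$.

On $J=[2^j,2^{j+1}]\cap[0,\bar s]$, $j\ge-2$, we use instead $|W''(u)-m^2|\lesssim W(u)^{1/2}$, which holds for all $u$. Thus
\[
\int_J|I_1|\,ds\lesssim2^{-j/2}\Big(\int_J\!\int\rho^2W\kappa^2w^2\,d\xi\,ds\Big)^{1/2}.
\]
The double integral is bounded by \eqref{max}. By \eqref{w2} and the flux bound, it is also $O(Z_02^{-j/2}M(2^j))$. Hence
\[
\int_J|I_1|\,ds\lesssim\min\big(S^{-1/60},\,S\,2^{-j/8}\big).
\]
The sum over $j$ is $O(S^{-1/60}\log S)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u_\eps$ be the solutions fixed in Section \ref{S.focus}. Their data have the required properties by Proposition \ref{P1}.

\paragraph{1. The energy after the collapse.}
Let $t_1\le t\le t_2$ and $\bar s:=\eps^{-1/3}(t-T)$. By \eqref{null}, the null segment in Lemma \ref{L.out} lies within distance $C\eps^{5/3}M(\bar s)\lesssim\eps^{5/4}S$ of the point with time $t$ and $r=-(t-T)$. So it is contained in the domain of dependence, past and future, of the interval $|r+(t-T)|\le\eps^{6/5}$ at time $t$. The energy in that interval is at least the flux through the segment, which is at least $E-o(1)$. Since $u_\eps$ is even in $r$, this proves \eqref{concl2}.

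\paragraph{2. The phase after the collapse.}
The shell $\big||x|-(t-T)\big|\le\eps^{6/5}$ is a union of outgoing light cones. By the flux bound on each cone, the integral of $W(u_\eps)/\eps$ over the part of the shell with $t_1\le t\le t_2$ is $O(\eps^{6/5})$. Outside the shell we use \eqref{concl2}. With $\Phi$ as in \eqref{Phi}, we get
\[
\int_{t_1}^{t_2}\!\!\int|\nabla\Phi(u_\eps)|\,dx\,dt\lesssim\Big(\int_{t_1}^{t_2}\!\!\int\frac{W(u_\eps)}\eps\,dx\,dt\Big)^{1/2}\to0.
\]
Since $\Phi(u_\eps)$ vanishes for $|x|\ge2+t$, Poincar\'e's inequality shows that $\Phi(u_\eps)\to0$ in $L^1((t_1,t_2)\times\R^3)$.

\paragraph{3. Uniformity in time.}
By \eqref{Phi}, the functions $\Phi(u_\eps(t,\cdot))$ are bounded in $BV(\R^3)$ and are uniformly Lipschitz in $t$ with values in $L^1$. They are therefore precompact in $C([0,t_2];L^1(\R^3))$. By Proposition \ref{P1} and the previous step, the only possible limit is $\Phi(\sign_{\mathcal O})$. Finally, for $v=\pm1$ and every $\gamma>0$ we have $|u-v|\le\gamma+C_\gamma|\Phi(u)-\Phi(v)|$. This gives \eqref{concl1}.
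\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The space $\mathcal W$ is a $G_\delta$ subset of a complete metric space, so Baire's theorem applies. The number $K$ of Section \ref{S.focus} is absolute, so Proposition \ref{P1} provides the same data for all $W\in\mathcal W$.

For $j\ge3$, let $\mathcal W_j$ consist of those $W$ for which there is $\eps<1/j$ with the following property: the solution is smooth on $[0,j]$, and the left sides of \eqref{concl1} and \eqref{concl2}, with $t_1=T+1/j$ and $t_2=j$, are less than $1/j$. Such a solution is bounded on $[0,j]$, so continuous dependence on the nonlinearity shows that $\mathcal W_j$ is open. By Theorem \ref{main}, $\mathcal W_j$ contains every $W\in\mathcal W$ that satisfies \eqref{W2}, and these potentials are dense. Thus $\bigcap_j\mathcal W_j$ is residual.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bhno} G. Bellettini, J. Hoppe, M. Novaga and G. Orlandi, Closure and convexity results for closed relativistic strings, \emph{Complex Anal. Oper. Theory} 4 (2010).

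\bibitem{bno1} G. Bellettini, M. Novaga and G. Orlandi, Time-like minimal submanifolds as singular limits of nonlinear wave equations, \emph{Phys. D} 239 (2010); arXiv:0811.3741.

\bibitem{bno2} G. Bellettini, M. Novaga and G. Orlandi, Lorentzian varifolds and applications to closed relativistic strings, arXiv:1106.3596.

\bibitem{bp} J. J. Blanco-Pillado, M. Elley, F. Ferrer, A. Garc\'ia Mart\'in-Caro, D. Jim\'enez-Aguilar, O. Pujol\`as and J. S. Valbuena-Berm\'udez, Cuspidal singularities in collapsing domain walls, arXiv:2605.22974.

\bibitem{cr} R. Carles and J. Rauch, Focusing of spherical nonlinear pulses in $\R^{1+3}$, III. Sub and supercritical cases, arXiv:math/0212288.

\bibitem{dpjm} M. del Pino, R. L. Jerrard and M. Musso, Interface dynamics in semilinear wave equations, \emph{Comm. Math. Phys.} 373 (2020); arXiv:1808.02471.

\bibitem{esj} M. El Smaily and R. L. Jerrard, A refined description of evolving interfaces in certain nonlinear wave equations, arXiv:1708.06804.

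\bibitem{galjer} B. Galv\~ao-Sousa and R. L. Jerrard, Accelerating fronts in semilinear wave equations, \emph{Rend. Circ. Mat. Palermo} 64 (2015).

\bibitem{hs} M. Hindmarsh and P. Salmi, Oscillons and domain walls, arXiv:0712.0614.

\bibitem{jer} R. L. Jerrard, Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space, \emph{Anal. PDE} 4 (2011).

\bibitem{jorgens} K. J\"orgens, Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen, \emph{Math. Z.} 77 (1961).

\bibitem{lt} H. Lindblad and T. Tao, Asymptotic decay for a one-dimensional nonlinear wave equation, \emph{Anal. PDE} 5 (2012); arXiv:1011.0949.

\bibitem{neu} J. C. Neu, Kinks and the minimal surface equation in Minkowski space, \emph{Phys. D} 43 (1990).

\bibitem{nt} L. Nguyen and G. Tian, On smoothness of timelike maximal cylinders in three-dimensional vacuum spacetimes, \emph{Classical Quantum Gravity} 30 (2013).

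\bibitem{wy} D. Wei and S. Yang, Asymptotic decay for defocusing semilinear wave equations in $\R^{1+1}$, arXiv:2003.12264.

\bibitem{widrow} L. M. Widrow, Dynamics of thick domain walls, \emph{Phys. Rev. D} 40 (1989).

\end{thebibliography}

\end{document}
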